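# Algebraic independence of E-values and M-values, the digits of *e*, and Mahler's classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the values of Siegel E-functions and the values of Mahler M-functions at algebraic points generate linearly disjoint algebras over $\overline{\mathbb Q}$. We also prove that every irrational real E-value has superlinear block complexity in every integer base. In particular, no finite automaton generates the digits of $e$. Both results come from an approximation theorem which also gives Schmidt's Subspace Theorem for values of E-functions with rational coefficients. Finally, we show that all transcendental E-values and M-values are S-numbers, as conjectured by Adamczewski and Faverjon and, for automatic numbers, by Becker.

## 1. Introduction

An *E-function* is a series $f=\sum f_nz^n/n!\in\overline{\mathbb Q}[[z]]$ satisfying a nonzero linear differential equation over $\overline{\mathbb Q}(z)$, such that the conjugates of $f_n$ and a common denominator of $f_0,\dots,f_n$ have modulus at most $C^{n+1}$. For a number field $K\subset\mathbb C$, let $\mathbf E_K$ be the ring of values at $1$ of E-functions in $K[[z]]$, and let $F_K$ be its fraction field. The ring $\mathbf E=\bigcup_K\mathbf E_K$ of *E-values* consists of all values of E-functions at algebraic points.

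An *M-function* is a series $g\in\overline{\mathbb Q}[[z]]$ satisfying
$$p_0(z)g(z)+p_1(z)g(z^q)+\dots+p_m(z)g(z^{q^m})=0$$
for some integer $q\ge2$ and some $p_i\in\overline{\mathbb Q}[z]$ with $p_0p_m\ne0$. Its coefficients lie in a number field, and it is meromorphic in the unit disc. An *M-value* is a number $g(\alpha)$, where $\alpha$ is algebraic, $0<|\alpha|<1$, and $\alpha$ is not a pole. Every automatic real number is an M-value. Let $\mathbf M$ be the $\overline{\mathbb Q}$-algebra generated by all M-values, for all $q$ and $\alpha$.

### Results and previous work

Adamczewski and Faverjon [AF1] showed that all algebraic relations among E-values have a functional origin. They proved the same for M-values with fixed $q$ and $\alpha$, and later reduced all relations in $\mathbf M$ to that case [AF5]. This leaves the relations that mix the two classes. To my knowledge, it was not even known whether $e$ is an M-value.

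**Theorem A.** *The algebras $\mathbf E$ and $\mathbf M$ are linearly disjoint over $\overline{\mathbb Q}$.*

So the ideal of algebraic relations among $\xi_1,\dots,\xi_r\in\mathbf E$ and $\eta_1,\dots,\eta_s\in\mathbf M$ is generated by the relations among the $\xi_i$ and the relations among the $\eta_j$. In particular $\mathbf E\cap\mathbf M=\overline{\mathbb Q}$. For example, $e$ and $\sum_n2^{-2^n}$ are algebraically independent.

Let $p(\eta,b,n)$ be the number of distinct blocks of length $n$ in the base-$b$ expansion of $\eta$. Adamczewski and Bugeaud [AB1] proved that $p(\eta,b,n)/n\to\infty$ for algebraic irrationals. For $e$, and for other numbers of irrationality exponent $2$, the known bounds were $p-n\to\infty$ [A], explicit lower bounds greater than $1$ for $\liminf p/n$ [BK], and $\limsup p/n\ge4/3$ [BKK]. These do not rule out automaticity, which only forces $p=O(n)$.

**Theorem B.** *Let $\eta$ be an irrational real number that is algebraic over the fraction field of $\mathbf E$. Then, for every integer $b\ge2$,*
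$$\lim_{n\to\infty}\frac{p(\eta,b,n)}{n}=\infty .$$
*In particular, $e$, $e^{\sqrt2}$, $\tan 1$ and $J_0(1)$ are not automatic in any base.*

Chudnovsky [Ch] announced an optimal linear independence measure for arbitrary elements of $\mathbf E_{\mathbb Q}$, but his zero estimate has a gap (see [FR]). Such a measure is classical when the functions form a complete differential system [Sh]. After work of Zudilin [Z], Fischler and Rivoal [FR] proved it for the pair $1,\xi$. We obtain the general case, and more.

**Theorem C.** *Let $L_1,\dots,L_M$ be linearly independent linear forms in $M$ variables with coefficients in $F_{\mathbb Q}$, and let $\varepsilon>0$. The solutions $x\in\mathbb Z^M\setminus\{0\}$ of*
$$|L_1(x)\cdots L_M(x)|\le|x|^{-\varepsilon}$$
*lie in finitely many proper subspaces of $\mathbb Q^M$. Consequently, if $\xi_1,\dots,\xi_M\in F_{\mathbb Q}$ are linearly independent over $\mathbb Q$, then $|\sum x_i\xi_i|\gg|x|^{1-M-\varepsilon}$ for all nonzero $x\in\mathbb Z^M$.*

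Let $w_n(\xi)$ be the supremum of the $w$ for which infinitely many $P\in\mathbb Z[X]$ of degree at most $n$ satisfy $0<|P(\xi)|\le H(P)^{-w}$. Here $H(P)$ is the largest modulus of a coefficient. A transcendental $\xi$ is an *S-number* if $w_n(\xi)=O(n)$. For general E-values and M-values, the best known bound was $w_n=O(n^\tau)$, where $\tau$ is the transcendence degree of an ambient system of functions [AF3, AF4].

**Theorem D.** *Every transcendental E-value and every transcendental M-value is an S-number. If $\xi\in F_K$ is transcendental and $d=[K:\mathbb Q]$, then $w_n(\xi)\le4d^2n-1$. If $K=\mathbb Q$, then $w_n(\xi)=n$.*

This proves Conjecture 2.1 of [AF2]. It includes Becker's conjecture that irrational automatic numbers are S-numbers. These were known to be S- or T-numbers [AB2].

### Method and external results

Section 2 uses Chudnovsky's graded Padé approximants, as do [Z] and [FR]. The main difficulty in those papers is to show that the approximants have full rank. We avoid this by working in a differential submodule of least slope, as in the Harder–Narasimhan arguments of [FW], and then taking leading coefficients.

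Section 4 turns the result into an independence criterion. The use of subspace theorems for M-values and for digits goes back to [CZ] and [AB1].

Besides standard facts about heights, Siegel's lemma and Mahler's classification, we use three results.

* **André** [An, Théorèmes 4.2 and 4.3]. Every E-function is annihilated by a monic differential operator with coefficients in $\overline{\mathbb Q}[z,1/z]$.
* **Adamczewski–Bugeaud** [AB1]. Theorem B holds when $\eta$ is algebraic.
* **Ghioca–Xie** [GX]. The dynamical Mordell–Lang conjecture holds in characteristic zero for $\Phi(z,a)=(z^q,aB(z))$, where $q\ge2$ and $B$ is an invertible matrix of rational functions. Thus, if a polynomial vanishes at $\Phi^n(x)$ for infinitely many $n$ along a well-defined orbit, it does so for all $n$ in an infinite arithmetic progression. This is used only in Section 7.

**Notation.** Throughout, $K\subset\mathbb C$ is a number field of degree $d$ with ring of integers $\mathcal O$. We write $|y|$ for the maximum norm, and $\|u\|$ for the largest modulus of a conjugate of a coordinate of $u$. For an algebraic vector, $H(y)$ is the absolute projective Weil height, and $h(y)=\log H(1:y)$.

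## 2. The approximation theorem

**Theorem 2.1.** *Let $\ell_1,\dots,\ell_r$ be linear forms in $M$ variables with coefficients in $F_K$. Let $c_1,\dots,c_r\ge0$ and $\gamma>(c_1+\dots+c_r)/M$. There is a nonzero subspace $U\subset K^M$ which, for every sufficiently large real $Q$, is spanned by vectors $u\in\mathcal O^M$ satisfying*
$$\|u\|\le Q^\gamma,\qquad|\ell_i(u)|\le Q^{\gamma-c_i}\quad(1\le i\le r).$$

The essential point is that $U$ does not depend on $Q$. We first recall a lemma of Shidlovskii, with its proof.

**Lemma 2.2.** *Let $\partial=d/dz+A$ act on $K(z)^v$, where the matrix $A$ has no pole at $1$. The reduced echelon bases of the $\partial$-stable subspaces have entries of uniformly bounded degree.*

*Proof.* Let $Y$ be a holomorphic fundamental matrix of $\partial Y=0$ near $1$. Extend a stable subspace to the field of meromorphic germs at $1$, and take its reduced echelon basis in the coordinates given by $Y$. The derivatives of these basis vectors lie in the subspace and have zero pivot coordinates, so they vanish. The subspace therefore has a basis matrix $YC$ with $C$ constant.

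By the Cauchy–Binet formula, the maximal minors of $YC$ lie in the finite-dimensional $\mathbb C$-space $\mathcal H$ spanned by all minors of $Y$. So each entry of the echelon basis in the original coordinates is a quotient of two elements of $\mathcal H$.

In a suitable $\mathbb C(z)$-basis of $\mathbb C(z)\mathcal H$, all elements of $\mathcal H$ have polynomial coordinates of bounded degree. A rational function that is a quotient of two such elements is a quotient of two such coordinates. ∎

*Proof of Theorem 2.1.* We may decrease $\gamma$ slightly, so constant factors are harmless. We may therefore assume that the $\ell_i$ have coefficients in $\mathbf E_K$. Let $\Lambda(z)$ be an $r\times M$ matrix of E-functions over $K$ such that the rows of $\Lambda(1)$ are the $\ell_i$.

**Step 1. A differential module.** Apply a $K$-linear retraction $\overline{\mathbb Q}\to K$ to the coefficients of André's operators. This shows that each entry of $\Lambda$ is annihilated by a monic operator over $K[z,1/z]$. As this ring is Noetherian, the derivatives of $\Lambda$ span a finitely generated module over it. Hence, for some $s\ge1$,
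$$\Lambda^{(s)}=\sum_{j<s}b_j\Lambda^{(j)},\qquad b_j\in K[z,1/z].$$

Introduce variables $a_0,\dots,a_{s-1}$ and put $a_{-1}=0$. Extend $d/dz$ to a derivation $\partial$ of $K((z))[a]$ by
$$\partial a_j=-a_{j-1}-b_ja_{s-1}.$$
Then $\widetilde\Lambda=\sum_{j<s}a_j\Lambda^{(j)}$ satisfies $\partial\widetilde\Lambda=0$.

Fix $N$ so large that
$$\frac{c_1+\dots+c_r}{M}\cdot\frac{N+s}{N+1}<\gamma.\tag{1}$$
Let $\mathcal V$ be the $K(z)$-space of $M$-tuples of forms of degree $N$ in $a$, with coordinates given by the monomials. It is stable under $\partial$, whose matrix has entries in $K[z,1/z]$.

For $P\in\mathcal V$, let $R_i(P)$ be the $i$-th entry of $\widetilde\Lambda P$. It is a form of degree $N+1$ in $a$, and
$$R_i(\partial P)=\partial R_i(P).\tag{2}$$
Each of its $\binom{N+s}{s-1}$ coefficients is a linear form in $P$ whose coefficients are E-functions. Call these linear forms the *conditions of weight $c_i$*.

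**Step 2. A subspace of least slope.** List all the conditions in order of nonincreasing weight. Given a nonzero subspace $\mathcal W\subset\mathcal V$, call a condition *selected* if its restriction to $\mathcal W\otimes K((z))$ is not a $K((z))$-linear combination of the restrictions of earlier conditions. Define
$$\lambda(\mathcal W)=\frac{\text{sum of the weights of the selected conditions}}{\dim\mathcal W}.$$
This function takes finitely many values. Since $\dim\mathcal V=M\binom{N+s-1}{s-1}$, inequality (1) gives $\lambda(\mathcal V)<\gamma$.

Among the nonzero $\partial$-stable subspaces, choose $\mathcal W$ with $\lambda=\lambda(\mathcal W)$ minimal and, subject to this, with $m=\dim\mathcal W$ minimal. Fix $\varepsilon>0$ so small that $\lambda+(m+1)\varepsilon<\gamma$ and
$$\lambda(\mathcal W')\ge\lambda+2\varepsilon\quad\text{for every stable subspace }0\ne\mathcal W'\subsetneq\mathcal W.\tag{3}$$

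The elements of $\mathcal W$ with polynomial coordinates form a free $K[z]$-module. Choose a basis $w_1,\dots,w_m$ with coordinates in $\mathcal O[z]$. This module is saturated, so $w_1(1),\dots,w_m(1)$ are linearly independent. Let $W_1$ be their $K$-span.

We have $\partial w_j\in\bigoplus_iK[z,1/z]w_i$. So we can choose a positive integer $\nu$ such that all $z^\nu b_j$ are polynomials and $\theta=\nu z^\nu\partial$ preserves $\bigoplus_i\mathcal O[z]w_i$.

From now on $n$ is a large integer. Implied constants depend only on the data fixed so far.

**Step 3. The auxiliary vector.** Put $D=\lceil(\lambda+\varepsilon)n\rceil$. We look for
$$P=D!\sum_{j=1}^m\sum_{k=0}^Dp_{jk}\frac{z^k}{k!}\,w_j,\qquad p_{jk}\in\mathcal O,$$
such that $\operatorname{ord}_0\varphi(P)\ge cn$ for each selected condition $\varphi$ of weight $c$.

For any condition $\varphi$, the series $\varphi(w_j)=\sum_l\varphi_{jl}z^l/l!$ is an E-function, and
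$$\varphi(P)=D!\sum_{l\ge0}\frac{z^l}{l!}\sum_{j,k}\binom lkp_{jk}\varphi_{j,l-k}.\tag{4}$$
We get at most $m\lambda n+m$ linear equations in at least $m(\lambda+\varepsilon)n+m$ unknowns. After removing the factors $D!/l!$ and clearing denominators, their coefficients lie in $\mathcal O$ and have all conjugates bounded by $e^{O(n)}$. Siegel's lemma gives a nonzero solution with $\|p_{jk}\|\le e^{O(n)}$.

On $\mathcal W$, each condition is a fixed combination of selected conditions of at least the same weight. Also, $\theta$ does not lower orders at $0$. By (2),
$$\operatorname{ord}_0R_i(\theta^kP)\ge c_in-O(1)\qquad(k\ge0).\tag{5}$$

**Step 4. The rank.** Let $\mathcal W'\subset\mathcal W$ be the span of all the $\theta^kP$, and let $\rho$ be its dimension. It is stable, and $\Pi=(P,\theta P,\dots,\theta^{\rho-1}P)$ is a basis matrix. Write $\Pi=E\Delta$, where $E$ is the reduced echelon basis matrix. Then $\Delta$ is a square submatrix of $\Pi$. Its determinant is a nonzero polynomial, and
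$$\deg\det\Delta\le\rho(\lambda+\varepsilon)n+O(1).\tag{6}$$

Complete the selected conditions for $\mathcal W'$, using coordinate forms, to a basis of the dual of $\mathcal W'\otimes K((z))$. Let $\Gamma$ be the matrix with these rows. There are finitely many possibilities for $\Gamma$.

By Lemma 2.2, after multiplication by a nonzero polynomial, $\det(\Gamma E)$ is a nonzero element of a fixed finite-dimensional $K$-space of power series. Orders of vanishing are bounded on such a space, so $\operatorname{ord}_0\det(\Gamma E)\le O(1)$. Applying (5) to the rows of $\Gamma\Pi=(\Gamma E)\Delta$ gives
$$\operatorname{ord}_0\det\Delta\ge\rho\,\lambda(\mathcal W')\,n-O(1).\tag{7}$$

For large $n$, (3), (6) and (7) force $\mathcal W'=\mathcal W$. They then give $\operatorname{ord}_1\det\Delta\le m\varepsilon n+O(1)$. The determinant of $\Pi$ in the basis $(w_j)$ divides $\det\Delta$. Its order $\tau$ at $1$ therefore satisfies $\tau\le m\varepsilon n+O(1)$.

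We claim that
$$\text{the vectors }(\theta^kP)(1),\quad0\le k<\tau+m,\quad\text{span }W_1.\tag{8}$$
Near $1$, make a holomorphic invertible change of the basis $(w_j)$ so that $\partial$ acts on coordinates as $d/dz$. Suppose that (8) fails. After a further constant change of basis, the first coordinate of $P$ vanishes at $1$ to order at least $\tau+m$. The first row of $\Pi$ then vanishes to order at least $\tau+1$, which contradicts the definition of $\tau$.

**Step 5. Estimates.** Let $k<\tau+m$. The coordinates of $\theta^kP$ have degree $O(n)$, so each application of $\theta$ multiplies the size of their coefficients by $O(n)$. Thus $(\theta^kP)(1)$ is integral, and
$$\|(\theta^kP)(1)\|\le D!\,n^ke^{O(n)}.$$

By (4) and (5), the coefficients of $R_i(P)$ are bounded on $|z|\le2$ by $D!\,n^{-c_in}e^{O(n)}$. Now apply $\theta$ repeatedly, starting on the disc $|z-1|\le1$ and decreasing the radius by $1/(k+1)$ each time. By Cauchy's inequality, each application costs a factor $O(n)$. Hence the coefficients of $R_i(\theta^kP)(1)$ are at most $D!\,n^{k-c_in}e^{O(n)}$.

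Fix $\gamma'$ with $\lambda+(m+1)\varepsilon<\gamma'<\gamma$. For large $n$, these two bounds are at most
$$n^{\gamma'n}\qquad\text{and}\qquad n^{(\gamma'-c_i)n}.\tag{9}$$

**Step 6. Leading coefficients.** Among the monomials in $a$ that occur in some element of $W_1$, choose $a^\mu$ with the largest exponent of $a_0$. Let $\pi:W_1\to K^M$ extract the coefficient of $a^\mu$. Put $U=\pi(W_1)$. This space is nonzero and does not depend on $n$.

For $w\in W_1$, the coefficient of $a_0a^\mu$ in $\widetilde\Lambda(1)w$ is exactly $\Lambda(1)\pi(w)$. Indeed, any other contribution would come from a monomial $a_0a^\mu/a_j$ with $j\ge1$, and these do not occur in $w$.

By (8) and (9), the integral vectors $u=\pi((\theta^kP)(1))$ span $U$ and satisfy $\|u\|\le n^{\gamma'n}$ and $|\ell_i(u)|\le n^{(\gamma'-c_i)n}$. Given $Q$, take the largest $n$ with $n^n\le Q$. Then $n^n=Q^{1-o(1)}$, and the theorem follows. ∎

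## 3. Diophantine consequences

### Proof of Theorem C

Suppose that the first assertion fails. Then there is a sequence of solutions $x_n$ such that every proper rational subspace contains only finitely many terms, and $|x_n|\to\infty$.

Pass to a subsequence on which each $\log|L_i(x_n)|/\log|x_n|$ converges in $[-\infty,1]$. We can then choose real numbers $\sigma_i$ with $\sum\sigma_i<0$ and $|L_i(x_n)|\le|x_n|^{\sigma_i}$ for large $n$.

Define the dual forms $\ell_i$ by $u\cdot x=\sum\ell_i(u)L_i(x)$. Choose $C$ such that all $c_i=C+\sigma_i$ are nonnegative, and choose $\gamma$ with $\sum c_i/M<\gamma<C$. Apply Theorem 2.1 with $K=\mathbb Q$ and $Q=|x_n|$. The resulting integer vectors satisfy
$$|u\cdot x_n|\le MQ^{\gamma-C}<1$$
for large $n$. So $x_n$ lies in the fixed proper subspace $U^\perp$, a contradiction.

For the second assertion, take $L_1=\sum\xi_ix_i$ and $L_i=x_i$ for $i\ge2$. On each exceptional subspace, choose a basis of the integer lattice and use induction on $M$. ∎

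### Two inequalities over number fields

**Proposition 3.1.** *Let $W\subset\mathbb C^M$ be a subspace defined over $F_K$, with $\dim W<M/(2d)$. There is a proper subspace $Z\subset K^M$ such that*
$$\operatorname{dist}(y,W)\gg|y|\,H(y)^{-2d}\qquad(y\in K^M\setminus Z).$$

*Proof.* We may assume $W\ne0$. Take a basis $(w_i)$ of $W$ with coordinates in $F_K$. Apply Theorem 2.1 to $\ell_i(u)=u\cdot w_i$, with $c_i=1$ and $\gamma=1/(2d)$. Put $Z=U^\perp$.

Let $y\notin Z$, and put $\delta=\operatorname{dist}(y,W)/|y|$. For every large $Q$, one of the vectors $u$ given by the theorem satisfies $u\cdot y\ne0$. Writing $y$ as a nearest point of $W$ plus an error gives
$$|u\cdot y|\ll Q^\gamma(\delta+Q^{-1})|y|.$$
Since $u$ is integral, the product formula gives
$$1\le\frac{|u\cdot y|}{|y|}(M\|u\|)^{d-1}H(y)^d\ll(\delta+Q^{-1})Q^{1/2}H(y)^d.$$
Take $Q=CH(y)^{2d}$ with $C$ a large constant. The term containing $Q^{-1}$ is absorbed, and $\delta\gg H(y)^{-2d}$. ∎

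**Proposition 3.2.** *Let $P\in F_K[X_0,\dots,X_t]$ be a form of degree $D$, with $t,D\ge1$. For all $x\in K^{t+1}$ with $P(x)\ne0$,*
$$|P(x)|\gg|x|^DH(x)^{-4d^2tD}.$$

*Proof.* Suppose that the ratio of the two sides tends to $0$ along a sequence $x_n$ with $P(x_n)\ne0$. Pass to a subsequence whose Zariski closure $X\subset\mathbb P^t_{\mathbb C}$ is minimal. A form vanishing at infinitely many $x_n$ then vanishes on $X$. Thus $X$ is irreducible. It is defined over $K$, and $P$ does not vanish on it.

Let $\chi$ be the Hilbert function of $X$. Fix a large $k$ and put $D'=2dtDk$. Then
$$\chi(D'-kD)>\Big(1-\frac1{2d}\Big)\chi(D').$$
This is immediate if $t=1$ and $X=\mathbb P^1$. Otherwise, as $k\to\infty$, the ratio $\chi(D'-kD)/\chi(D')$ tends to $(1-\frac1{2dt})^{\dim X}$, which exceeds $1-\frac1{2d}$.

Let $y(x)$ be a vector of $M=\chi(D')$ monomials forming a basis of the forms of degree $D'$ on $X$. On $X(K)$ we have $|y(x)|\asymp|x|^{D'}$ and $H(y(x))\le H(x)^{D'}$.

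Multiply $P^k$ by a monomial basis in degree $D'-kD$. This gives $\chi(D'-kD)$ independent linear forms in $y$, with coefficients in $F_K$. Their common kernel $W$ has dimension less than $M/(2d)$, and
$$\operatorname{dist}(y(x_n),W)\ll|P(x_n)|^k|x_n|^{D'-kD}.$$
Only finitely many $y(x_n)$ lie in the subspace $Z$ of Proposition 3.1. Hence $|P(x_n)|^k|x_n|^{-kD}\gg H(x_n)^{-2dD'}$. Taking $k$-th roots gives a contradiction. ∎

### Proof of Theorem D for elements of $F_K$

Apply Proposition 3.2 to $X_0+\xi X_1+\dots+\xi^nX_n$. For integer vectors $H(x)\le|x|$, so $w_n(\xi)\le4d^2n-1$.

If $K=\mathbb Q$, then $\xi$ is real. Theorem C gives $w_n(\xi)\le n$, and Dirichlet's principle gives equality. ∎

## 4. An independence criterion

Fix a nonprincipal ultrafilter on $\mathbb N$. "Almost all $n$" means all $n$ in some member of it. Let $\mathcal S$ be the field of complex sequences modulo equality for almost all $n$. It contains $\mathbb C$ as the constant sequences. A sequence taking finitely many values is constant in $\mathcal S$.

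A *frame* consists of a number field $K$, an integer $b\ge2$, positive integers $T_n\to\infty$, and points $x_n\in K^t$ with $t$ fixed and $h(x_n)=O(T_n)$.

A *monomial of level $D$* is a sequence $x_n^\mu b^{k_n}$, where $\mu\in\mathbb N^t$ does not depend on $n$, and
$$\mu_1+\dots+\mu_t\le D,\qquad k_n\in\mathbb Z,\qquad|k_n|\le DT_n.$$
Let $\mathcal A_D\subset\mathcal S$ be the $K$-span of these monomials. For $N\in\mathbb Z$, let $I_N\subset\mathcal S$ be the $\mathbb C$-space of sequences that are $O(e^{-NT_n})$ for almost all $n$. Then
$$\mathcal A_D\mathcal A_{D'}\subset\mathcal A_{D+D'},\qquad I_NI_{N'}\subset I_{N+N'}.$$

Call $\eta\in\mathbb C$ *approximable* in the frame if there is an integer $c\ge1$ such that
$$\eta\in\mathcal A_{cN}+I_N\qquad\text{for every }N\ge1.$$
Enlarging $K$ preserves this property.

**Lemma 4.1.** *A product of $j$ numbers that are approximable with constant $c$ lies in $\mathcal A_{c(N+j)}+I_N$ for every $N\ge1$. In particular, the approximable numbers form a $K$-algebra.*

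*Proof.* Taking differences of successive approximations, write each factor as $q_0+\dots+q_N$, with $q_i\in I_i$ for all $i$ and $q_i\in\mathcal A_{c(i+1)}$ for $i<N$. Expand the product. A term whose indices sum to at least $N$ lies in $I_N$. Every other term lies in $\mathcal A_{c(N+j)}$. ∎

**Theorem 4.2.** *Numbers that are approximable in a common frame and linearly independent over $\overline{\mathbb Q}$ are linearly independent over $\mathbf E$.*

The proof shows that a relation would force spaces of monomials to grow faster than any polynomial in their level.

*Proof.* Let $\eta_1,\dots,\eta_r$ be the numbers, with a common constant $c$. Suppose that $\sum\xi_i\eta_i=0$, with $\xi_i\in\mathbf E$ not all zero.

Enlarge $K$ so that all $\xi_i\in\mathbf E_K$, and put $F=K(\xi_1,\dots,\xi_r)$. Then replace $K$ by its algebraic closure in $F$, which is still a number field. Now $F\subset F_K$, and $F/K$ is a regular extension. Hence $F\otimes_K\mathbb C$ is a domain.

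Choose an integer $C_0\ge1$ such that, for every $D\ge1$, every finite tuple $y$ of monomials of level $D$ satisfies
$$|y_n|\le e^{C_0DT_n},\qquad h(y_n)\le C_0DT_n.$$
In Steps 1–3, $V$ is any $K$-space spanned by finitely many monomials of level $D$, one of which is $1$. Put $N=(2d+1)C_0D$, and let $\overline V$ be the image of $V$ in the complex vector space $\mathcal S/I_N$.

**Step 1.** We claim that
$$\dim_F(F\overline V)\ge\frac{\dim_KV}{2d}.\tag{10}$$
Let $y=(1,y^{(2)},\dots,y^{(M)})$ be a basis of $V$ made of monomials. Consider the linear forms $\ell$ over $F$ with $\ell(y)\in I_N$. Their common kernel $W\subset\mathbb C^M$ is defined over $F$ and has dimension $\dim_F(F\overline V)$. For almost all $n$,
$$\operatorname{dist}(y_n,W)\ll e^{-NT_n}.$$

If (10) fails, Proposition 3.1 applies to $W$. The coordinates of $y$ are linearly independent over $K$ in $\mathcal S$, so $y_n\notin Z$ for almost all $n$. Since $|y_n|\ge1$, we get $\operatorname{dist}(y_n,W)\gg e^{-2dC_0DT_n}$. This contradicts the choice of $N$.

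**Step 2.** Let $B$ be a finite-dimensional $K$-subspace of $\mathcal S/I_N$, and put $B'=\sum\eta_iB$.

The element $S=\sum\xi_i\otimes\eta_i$ of the domain $F\otimes_K\mathbb C$ is nonzero, because the $\eta_i$ are independent over $K$. It therefore acts injectively on the free module $F\otimes_K(\mathcal S/I_N)$. In
$$F\otimes_KB\xrightarrow{\ S\ }F\otimes_KB'\longrightarrow FB',$$
the first map is injective and the second is surjective. The composite is zero, because $\sum\xi_i\eta_i=0$. Therefore
$$\dim_KB'\ge\dim_KB+\dim_F(FB').$$
Also $\dim_F(FB')\ge\dim_F(FB)$, since $B'\supset\eta_1B$. Iterating $D$ times from $B=\overline V$ and using (10), we obtain
$$\dim_K\sum_{\nu_1+\dots+\nu_r=D}\eta^\nu\overline V\ \ge\ \frac D{2d}\dim_KV.\tag{11}$$

**Step 3.** Put $C_1=c((2d+2)C_0+1)$. By Lemma 4.1, each $\eta^\nu$ in (11) lies in $\mathcal A_{C_1D}+I_{N+C_0D}$. Let $\Sigma_D$ be a finite set of monomials of level $C_1D$ that contains $1$ and suffices to write these approximations. It does not depend on $V$.

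Write $\Sigma_DV$ for the $K$-span of the products. Since $V\subset I_{-C_0D}$, we have $\eta^\nu V\subset\Sigma_DV+I_N$. So (11) gives
$$\dim_K(\Sigma_DV)\ge\frac D{2d}\dim_KV.\tag{12}$$

**Step 4.** Put $C=C_1+1$. Fix $J\ge1$, and let $\Sigma=\Sigma_1\Sigma_C\cdots\Sigma_{C^{J-1}}$ be the set of products. Let $V_0$ be spanned by finitely many monomials of level $1$, including $1$. Applying (12) with $D=1,C,\dots,C^{J-1}$ in turn gives
$$\dim_K(\Sigma V_0)\ge(2d)^{-J}C^{J(J-1)/2}\dim_KV_0.\tag{13}$$

We now choose $V_0$ by a Følner-type argument. Let $k^{(1)},\dots,k^{(\rho)}$ be the exponent sequences of $b$ in the monomials of $\Sigma$. For $s\ge0$, let $B_s$ be spanned by the sequences $b^{f_n}$, where $f_n\in[0,T_n)$ is the residue modulo $T_n$ of
$$l_1k_n^{(1)}+\dots+l_\rho k_n^{(\rho)},$$
and the $l_i\in\{0,\dots,s\}$ do not depend on $n$. We have $1\in B_s$ and $\dim B_s\le(s+1)^\rho$. So $\dim B_{s+1}\le2\dim B_s$ for some $s$. Take $V_0=B_s$.

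A generator of $\Sigma B_s$ has the form
$$x_n^\mu b^{k_n^{(i)}+f_n}=x_n^\mu\,b^{g_nT_n}\,b^{f'_n},$$
where $\sum\mu_j\le C^J$, the sequence $b^{f'_n}$ is a generator of $B_{s+1}$, and $g_n$ is an integer with $|g_n|\le C^J$. The sequence $g_n$ is constant in $\mathcal S$. Hence
$$\dim_K(\Sigma B_s)\le2(C^J+1)^t(2C^J+1)\dim_KB_s.$$
The constants $C$, $d$ and $t$ do not depend on $J$. For large $J$, this contradicts (13). ∎

## 5. Proof of Theorem A

**Lemma 5.1.** *Let $\eta$ be an M-value. There exist a number field $K$, an integer $q\ge2$, a number $\beta\in K$ with $0<|\beta|<1$, and the following data:*

* *a column $G\in K[[z]]^s$, holomorphic on $|z|\le|\beta|$;*
* *a matrix $B\in\mathrm{GL}_s(K(z))$, defined and invertible on $0<|z|\le|\beta|$;*
* *a row $a_0\in K^s$.*

*With $z_n=\beta^{q^n}$ and $a_{n+1}=a_nB(z_n)$, they satisfy*
$$\eta=a_nG(z_n),\qquad h(z_n,a_n)=O(q^n).\tag{14}$$

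*Proof.* Write $\eta=g(\alpha)$. The column $\mathbf g=(g(z),\dots,g(z^{q^{m-1}}))$ satisfies $\mathbf g(z)=A(z)\mathbf g(z^q)$ with $A$ invertible. Let $K$ contain $\alpha$ and all the coefficients involved. Choose $k$ so large that, for $\beta=\alpha^{q^k}$, the vector $\mathbf g$ is holomorphic on $|z|\le|\beta|$ and $A$ is defined and invertible on $0<|z|\le|\beta|$.

Expand the identity
$$\mathbf g(z)=A(z)\cdots A(z^{q^{k-1}})\,\mathbf g(z^{q^k})$$
in Laurent series at $\alpha$, and take the constant term of the first coordinate. This gives $\eta=a_0G(\beta)$, where $a_0$ is a row over $K$ and $G=(\mathbf g,\mathbf g',\dots,\mathbf g^{(l)})$ for some $l$.

Differentiating the system gives $G(z)=B(z)G(z^q)$. The matrix $B$ is block triangular with diagonal blocks $(qz^{q-1})^jA(z)$, and its finite poles are poles of $A$. So $\eta=a_nG(z_n)$ for all $n$. Finally $h(a_{n+1})\le h(a_n)+O(q^n)$, which gives the height bound. ∎

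*Proof of Theorem A.* Take finitely many M-values, and apply Lemma 5.1 to each of them over a common field $K$. For each one, let $j=j(n)$ be the least integer with $q^j\ge n$. Collect all the resulting tuples $(z_j,a_j)$ into a single point $x_n$. Then $h(x_n)=O(n)$, so we have a frame with $T_n=n$ and $b=2$.

For each of the M-values, $|a_j|\le e^{O(n)}$ and $|z_j|\le|\beta|^n$. Truncate $G$ at degree $c'N$ in the identity $\eta=a_jG(z_j)$. The result is a polynomial in $x_n$ of degree at most $c'N+1$, with coefficients in $K$ that do not depend on $n$. If the integer $c'$ is large enough, the error is $O(e^{-Nn})$ for every $N\ge1$. So all these M-values are approximable.

By Lemma 4.1, any finitely many elements of $\mathbf M$ are approximable in a common frame. Theorem 4.2 now gives Theorem A. ∎

## 6. Proof of Theorem B

**Proposition 6.1.** *If $\eta\in[0,1)$ and $\liminf p(\eta,b,n)/n<\infty$, then $\eta$ is approximable in a frame with $K=\mathbb Q$.*

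*Proof.* Write $\eta=\sum_{i\ge1}\epsilon_ib^{-i}$. A *factor* is a block occurring in $\epsilon_1\epsilon_2\cdots$. Write $p(l)=p(\eta,b,l)$, and suppose that $p(l)\le Cl$ for infinitely many $l$.

The function $p$ is nondecreasing. Averaging its increments over $l/2\le m<l$ gives infinitely many $m$ with
$$p(m)\le2Cm,\qquad p(m+1)-p(m)\le3C.\tag{15}$$
Fix such an $m$.

**Standard and exceptional factors.** A word $v=v_1\cdots v_m$ has at most one extension $v\epsilon$ with a period at most $m/2$. Indeed, if $v\epsilon$ and $v\epsilon'$ have periods $j,j'\le m/2$, then
$$\epsilon=v_{m+1-j}=v_{m+1-j-j'}=v_{m+1-j'}=\epsilon'.$$

For each factor $v$ of length $m$, choose one factor $v\epsilon$ and call it *standard*. If one of the candidates has a period at most $m/2$, choose that one. Call the other factors of length $m+1$ *exceptional*.

By (15), there are at most $3C$ exceptional factors. None has a period at most $m/2$. So two occurrences of the same exceptional factor start more than $m/2$ positions apart.

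**Rational numbers attached to factors.** Send each factor $v$ of length $m$ to the last $m$ letters of its standard extension. Iterating this map and reading first letters gives an eventually periodic sequence, whose preperiod and period have total length at most $p(m)$. Let $r(v)\in[0,1]$ be the number with this sequence as its digits. Its denominator is at most $b^{p(m)}$.

For a factor $w=w_1\cdots w_{m+1}$, put
$$\delta(w)=\frac{w_1+r(w_2\cdots w_{m+1})}{b}-r(w_1\cdots w_m).$$
Then $|\delta(w)|\le1$ and $h(\delta(w))=O(m)$. Moreover, $\delta(w)=0$ when $w$ is standard. Telescoping gives
$$\eta=r(\epsilon_1\cdots\epsilon_m)+\sum_{i\ge0}b^{-i}\,\delta(\epsilon_{i+1}\cdots\epsilon_{i+m+1}).\tag{16}$$

**The frame.** Let $T_n$ run through the integers $m$ satisfying (15). Let $x_n$ consist of $r(\epsilon_1\cdots\epsilon_m)$ and the numbers $\delta(w)$ for exceptional $w$, padded with zeros to a fixed length. This defines a frame.

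Truncate (16) to $i<2Nm$. The error is at most $2b^{-2Nm}\le2e^{-Nm}$. At most $3C(4N+1)$ nonzero terms remain in the sum, and each is a coordinate of $x_n$ multiplied by some $b^{-i}$. The number of terms attached to each coordinate is bounded, hence constant for almost all $n$. Therefore $\eta\in\mathcal A_{2N}+I_N$. ∎

*Proof of Theorem B.* We may assume $0<\eta<1$. If the conclusion fails, then by Proposition 6.1 and Lemma 4.1 all powers of $\eta$ are approximable in one frame. By hypothesis they are linearly dependent over $\mathbf E$. By Theorem 4.2 they are linearly dependent over $\overline{\mathbb Q}$. So $\eta$ is an algebraic irrational, which contradicts [AB1]. ∎

## 7. Proof of Theorem D for M-values

Let $\eta$ be a transcendental M-value, with the data of Lemma 5.1. We prove the following statement.

> **(∗)** There is $c>0$ such that, for every $k\ge1$, only finitely many algebraic numbers $\zeta$ of degree $k$ satisfy $|\eta-\zeta|\le\exp(-ck^2h(\zeta))$.

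Since $e^{kh(\zeta)}$ is the Mahler measure of $\zeta$, statement (∗) bounds Koksma's exponent: $w_n^*(\eta)\le cn$. The classical inequality $w_n\le w_n^*+n-1$ (see [Bu, Chapter 3]) then shows that $\eta$ is an S-number.

The key is an auxiliary polynomial whose number of distinct irreducible factors is bounded independently of its degree.

**Step 1. A field of sequences.** The points $x_n=(z_n,a_n)$ form an orbit of $\Phi(z,a)=(z^q,aB(z))$. Among all infinite arithmetic progressions, choose one for which the ideal $\mathfrak p\subset K[z,a]$ of polynomials vanishing at the corresponding points is maximal. Restrict to this progression and renumber. This replaces $\Phi$ by an iterate of the same form, and $q$ and $\beta$ by powers of themselves. It preserves (14).

By [GX], a polynomial vanishing at infinitely many $x_n$ vanishes along a subprogression. By maximality, it lies in $\mathfrak p$. Hence $\mathfrak p$ is prime.

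Let $\mathcal F$ be the fraction field of $K[z,a]/\mathfrak p$. Each $f\in\mathcal F$ has a value $f_n=f(x_n)$ for all large $n$. If $f\ne0$, only finitely many of these values vanish. The shift $(\sigma f)_n=f_{n+1}$ is the endomorphism of $\mathcal F$ given by $\sigma z=z^q$ and $\sigma a=aB(z)$.

Choose a transcendence basis $z,u_1,\dots,u_\tau$ of $\mathcal F/K$ among the coordinates. Choose a nonzero $w\in K[z,u]$ such that the $i$-th coordinate of $wa$ is a root of a monic polynomial $\chi_i\in K[z,u][Y]$, for each $i$. Put
$$\chi(z,u,Y)=\prod\big(Y-\vartheta_1G_1(z)-\dots-\vartheta_sG_s(z)\big),$$
where each $\vartheta_i$ runs through the roots of $\chi_i$ with multiplicity.

This polynomial is monic in $Y$, say of degree $\rho$. Its coefficients are polynomials in $u$ over the ring of convergent series in $K[[z]]$. By (14),
$$\chi(z_n,u_n,w_n\eta)=0.\tag{17}$$

Let $\phi_1,\dots,\phi_\rho$ be the roots of $\chi$ in an algebraic closure of $K(u)((z))$. Extend the $z$-adic valuation $\operatorname{ord}$ to this closure. Since $\chi$ is monic with coefficients in $K(u)[[z]]$, we have $\operatorname{ord}\phi_i\ge0$. Put
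$$J=\rho\,[\mathcal F:K(z,u)].$$

**Step 2. The auxiliary polynomial.** Let $L$ be a large integer. The positive constants $c_1,c_2,\dots$ and all implied constants below are independent of $L$, $k$ and $n$. Estimates involving $n$ hold for $n\ge n_0(L)$.

For $P_0\in K[z,u,Y]$ of total degree at most $L$, the remainder modulo $\chi$ has degree $O(L)$ in $u$. Making this remainder divisible by $z^N$ imposes $O(NL^\tau)$ linear conditions over $K$. There are at least $L^{\tau+2}/(\tau+2)!$ unknowns. So we can find $P_0\ne0$ with
$$\operatorname{ord}P_0(z,u,\phi_i)\ge N=\lfloor c_1L^2\rfloor\qquad(1\le i\le\rho).$$

We now use Gelfond's device of passing to irreducible factors. Degree and order are both additive. So for each $i$, some irreducible factor $R_i$ of $P_0$ satisfies
$$\operatorname{ord}R_i(z,u,\phi_i)\ge\frac NL\deg R_i.$$
Put $P=\prod_iR_i^{\lceil L/\deg R_i\rceil}$. Then
$$\deg P\le2\rho L,\qquad\operatorname{ord}P(z,u,\phi_i)\ge N\quad(1\le i\le\rho).$$

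Each $R_i$ is either a unit or irreducible in $K(z,u)[Y]$. It therefore has at most $[\mathcal F:K(z,u)]$ irreducible factors over $\mathcal F$. Consequently,
$$P(z,u,wY)\text{ has at most }J\text{ distinct monic irreducible factors in }\mathcal F[Y].\tag{18}$$

**Step 3. Estimates.** Put $P_n(Y)=P(z_n,u_n,w_nY)$. The characteristic polynomial of multiplication by $P$ modulo $\chi$ is
$$\prod_i\big(X-P(z,u,\phi_i)\big)=X^\rho+\gamma_1X^{\rho-1}+\dots+\gamma_\rho.$$
Each $\gamma_j$ is a polynomial of degree $O(L)$ in $u$, whose coefficients are convergent series divisible by $z^{jN}$.

By (17) and the Cayley–Hamilton theorem, $P_n(\eta)$ is a root of the specialization of this polynomial at $(z_n,u_n)$. Hence, for $L\ge L_0$,
$$|P_n(\eta)|\le2\max_j|\gamma_j(z_n,u_n)|^{1/j}\le|z_n|^Ne^{O(Lq^n)}\le e^{-c_2L^2q^n}.\tag{19}$$

Let $\zeta$ have degree $k$, with $|\eta-\zeta|\le1$ and $h(\zeta)\le q^n$. The number $P_n(\zeta)$ has degree at most $dk$ and height $O(Lq^n)$. Liouville's inequality and a bound for $P_n'$ give
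$$P_n(\zeta)=0\quad\text{or}\quad|P_n(\zeta)|\ge e^{-c_3kLq^n},\tag{20}$$
$$|P_n(\zeta)-P_n(\eta)|\le e^{c_3Lq^n}|\zeta-\eta|.\tag{21}$$

**Step 4. Conclusion.** Choose an integer $c_4\ge\max(L_0,2c_3/c_2)$, and put $c=3c_3c_4q^{J+1}$. Fix $k$ and take $L=c_4k$. Suppose that infinitely many $\zeta$ of degree $k$ satisfy the inequality in (∗). Their heights tend to infinity, by Northcott's theorem.

For each such $\zeta$ of large height, there are $J+1$ consecutive integers $n$ with
$$h(\zeta)\le q^n<q^{J+1}h(\zeta).$$
For these $n$ we have $|\eta-\zeta|\le e^{-3c_3kLq^n}$. Then (19) and (21) give $|P_n(\zeta)|\le2e^{-2c_3kLq^n}$, and (20) forces $P_n(\zeta)=0$.

By (18) and the pigeonhole principle, $\zeta$ is a common root of the specializations $S_n$ and $S_{n+j}$. Here $S\in\mathcal F[Y]$ is a monic irreducible factor of $P(z,u,wY)$, and $1\le j\le J$. Keep infinitely many $\zeta$ with the same $S$ and $j$.

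The resultant of $S$ and $\sigma^jS$ is an element of $\mathcal F$ with infinitely many zero values, so it is zero. Both polynomials are monic of the same degree, and $S$ is irreducible. Hence $\sigma^jS=S$.

The sequence of monic polynomials $S_n$ is therefore eventually periodic, and so has only finitely many roots altogether. This contradicts the existence of infinitely many $\zeta$. Statement (∗) follows, and Theorem D is proved. ∎
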